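\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M(r,\alpha)}
\newcommand{\ii}{\mathbf i}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\hN}{\hat N}
\newcommand{\nrm}[2]{\|#1\|_{N,#2}}
\newcommand{\rnm}[2]{|\!|\!|#1|\!|\!|_{N,#2}}

\newtheorem{twr}{Theorem}[section]
\newtheorem{lem}[twr]{Lemma}
\newtheorem{prop}[twr]{Proposition}
\newtheorem{cor}[twr]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[twr]{Remark}
\newtheorem{ex}[twr]{Example}

\begin{document}

\title{Tail and moment estimates for random chaoses of any order under a single moment condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove matching upper and lower bounds for tails and moments of chaoses of arbitrary order $d$ in independent centered random variables which satisfy $\|X\|_r\le\alpha\|X\|_2$ for one exponent $r>2$. The bounds are deterministic and their constants depend only on $d,r,\alpha$. For identically distributed variables the formula for the $p$-th moment covers every centered law in $L_p$, and the tail bounds hold if and only if some moment of order $r>2$ is finite.

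\medskip\noindent\textbf{\textit{AMS MSC:}} 60E15
\end{abstract}

\section{Introduction}

Let $X_1,\ldots,X_n$ be independent random variables and let $(a_{i_1,\ldots,i_d})$ be a symmetric real array which vanishes whenever two indices coincide. The associated chaos of order $d$ is
$$S=\sum_{i_1,\ldots,i_d}a_{i_1,\ldots,i_d}X_{i_1}\cdots X_{i_d}.$$
One would like to read off the tails of $S$ and the norms $\|S\|_p=(\E|S|^p)^{1/p}$ from the coefficients and the laws of the $X_i$, up to constants independent of $n$ and $p$.

For $d=1$ the moments were described by Gluskin and Kwapie\'n \cite{GK} for symmetric variables with log-concave tails, and by Lata{\l}a \cite{L97} for all symmetric variables. The known formulas for $d\ge2$ require the distributions to be regular at every scale. They cover Gaussian variables \cite{L06}, log-concave tails for $d\le3$ \cite{L99,AL}, and log-convex tails \cite{KL}. Meller \cite{M19} treated $d=2$ for symmetric variables such that
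\begin{equation}\label{doubling}
\|X_i\|_{2p}\le K\|X_i\|_p\qquad\text{for all }p\ge1,
\end{equation}
and he has recently extended this result to all orders \cite{M26}. Zhao \cite{Z} transferred it to centered variables and Banach space valued coefficients, again under \eqref{doubling}. Upper bounds are available in greater generality \cite{GLZ,Ad,BS}, but in general they cannot be reversed with constants independent of $p$.

In this paper we replace the infinitely many conditions \eqref{doubling} with a single one:
\begin{equation}\label{single}
\|X_i\|_r\le\alpha\|X_i\|_2\qquad\text{for one fixed }r>2.
\end{equation}
For $r=4$ this is the case $p=2$ of \eqref{doubling}. Condition \eqref{doubling} forces the tails to decay at least at a stretched exponential rate. Under \eqref{single} they may be polynomial and arbitrarily irregular. We show that in every order \eqref{single} suffices for two-sided tail bounds in terms of the norms used in \cite{AL,M19,M26}, and that in the i.i.d.\ case it is also necessary. We also find a two-sided formula for the moments. It contains additional terms, which are indispensable once \eqref{doubling} fails. They are modelled on the formula of Kolesko and Lata{\l}a \cite{KL} for log-convex tails. (The constants in \cite{KL} depend on $d$ only, so that theorem is not a special case of ours.) The main theorem of \cite{M19} and its extension \cite[Theorem 1.2]{M26} follow from our result and are not used in its proof.

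The arguments of \cite{M19,M26} compare each $X_i$ with a product of boundedly many variables with log-concave tails, which is impossible under \eqref{single}. Our starting point is the entropy (PAC-Bayesian) method which Aden-Ali \cite{AA} applied to Gaussian chaoses and Meller \cite[Section 3]{M26} adapted to a class of subgaussian variables. There the parameters of a multilinear process are perturbed by Gaussian noise, and the variance of the perturbation is expanded into partition norms. We keep this expansion and make three changes. First, we use noise of Student type, for which the entropy of a shift grows only logarithmically; such priors are known from sparse regression \cite{DT}. Second, we truncate the summands inside the entropy inequality, as is done in robust statistics \cite{AC,AZ}. Third, we show that the coordinates affected by the truncation form, simultaneously for all values of the parameter, an admissible vector for the deterministic norm. This last step (Proposition \ref{decomp}) is the main new point. It plays the role of the combinatorial decomposition from \cite{LL} used in \cite{M19}.

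\section{Notation and main results}\label{s:main}

Let $[n]=\{1,\ldots,n\}$, and let $B_q^n$ be the unit ball of $\ell_q^n$. For $r>2$ and $\alpha\ge1$ we denote by $\M$ the class of random variables $X$ with
$$\E X=0,\qquad \|X\|_2=1/e,\qquad \|X\|_r\le\alpha\|X\|_2.$$
The normalization is that of \cite{M19}. It is no restriction, since scalar factors can be moved into the coefficients. Unless stated otherwise, $C\ge1$ and $c>0$ are constants which depend only on $d,r,\alpha$ and may change from line to line, and $a\sim b$ means $ca\le b\le Ca$.

Given independent variables $(X^k_i)_{k\le d,i\le n}$ from $\M$ and a real array $A=(a_\ii)_{\ii\in[n]^d}$, we consider the decoupled chaos
$$S_A=\sum_{\ii}a_\ii X^1_{i_1}\cdots X^d_{i_d}.$$
Put $N^k_i(t)=-\ln\Pro(|X^k_i|\ge|t|)\in[0,\infty]$ and
$$\hN^k_i(t)=\begin{cases}t^2&\text{for }|t|\le1,\\ N^k_i(t)&\text{for }|t|>1.\end{cases}$$
We drop the superfluous indices when there is only one sequence or one variable. By Chebyshev's inequality,
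\begin{equation}\label{cheb}
\hN^k_i(t)\ge2+2\ln|t|\ \text{ for }|t|>1,\qquad\text{and so}\qquad \hN^k_i(t)\ge\ln(1+t^2)\ \text{ for all }t.
\end{equation}

For $I\subset[d]$ write $\ii_I=(i_k)_{k\in I}$. If $s\in I$ and $x=(x_{\ii_I})$ is an array, let $\rho^s_i(x)$ be the Euclidean norm of the entries of $x$ with $i_s=i$. For $p\ge1$ set
$$T_p(I,s)=\Big\{x=(x_{\ii_I})\ \Big|\ \sum_i\hN^s_i(\rho^s_i(x))\le p\Big\},\qquad T^s_p=T_p(\{s\},s)\subset\R^n,$$
and define
\begin{equation}\label{norm}
\nrm{A}{p}=\max\ \sup\Big\{\sum_\ii a_\ii\prod_{l=1}^m x^l_{\ii_{I_l}}\ \Big|\ x^l\in T_p(I_l,s_l),\ l\le m\Big\}.
\end{equation}
The maximum is taken over all partitions $\{I_1,\ldots,I_m\}$ of $[d]$ and all choices of $s_l\in I_l$. Up to a factor depending on $d$, this is the sum of the partition norms of Adamczak and Lata{\l}a \cite{AL}. We also use the smaller quantity $\rnm{A}{p}$, defined by \eqref{norm} with the additional restriction
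\begin{equation}\label{reduced}
\max_i\rho^{s_l}_i(x^l)\le1\qquad\text{whenever }|I_l|\ge2.
\end{equation}
The distributions enter $\rnm{A}{p}$ only through the one-element blocks. All these parameter sets are bounded, symmetric and contain the Euclidean unit ball. Hence both quantities are norms, and they are nondecreasing in $p$.

Finally, $A_{\ii_I}=(a_\ii)_{\ii_{[d]\setminus I}}$ is the array of order $d-|I|$ obtained by fixing $\ii_I$. Its norms refer to the variables $X^k_i$ with $k\notin I$. An array of order $0$ is a number, and both of its norms are by definition its absolute value.

\begin{twr}\label{main}
Let $(X^k_i)_{k\le d,i\le n}$ be independent random variables from $\M$ and let $A$ be any real array of order $d$.

\noindent{\rm(a)} For every $p\ge1$,
\begin{equation}\label{tails}
\Pro\big(|S_A|>C\nrm{A}{Cp}\big)\le e^{-p}\qquad\text{and}\qquad\Pro\big(|S_A|\ge c\nrm{A}{p}\big)\ge e^{-Cp}.
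\end{equation}
{\rm(b)} If $p\ge2$ and all $X^k_i$ belong to $L_p$, then
\begin{equation}\label{moments}
\|S_A\|_p\sim\nrm{A}{p}+\sum_{\emptyset\ne I\subset[d]}\Big(\sum_{\ii_I}\nrm{A_{\ii_I}}{p}^p\prod_{k\in I}\|X^k_{i_k}\|_p^p\Big)^{1/p}.
\end{equation}
Both statements remain true with $\rnm{\cdot}{p}$ in place of $\nrm{\cdot}{p}$.
\end{twr}

For $1\le p\le2$ one simply has $\|S_A\|_p\sim(\sum_\ii a_\ii^2)^{1/2}$, by Lemma \ref{hyper}. For $d=2$ the norm $\nrm{A}{p}$ is the largest of
$$\sup_{x\in T^1_p,\,y\in T^2_p}\sum_{i,j}a_{i,j}x_iy_j,\qquad\sup_{x\in T^1_p}\sum_ix_i\Big(\sum_ja_{i,j}^2\Big)^{1/2},\qquad\sup_{y\in T^2_p}\sum_jy_j\Big(\sum_ia_{i,j}^2\Big)^{1/2},$$
which are the three terms of \cite[Theorem 2.1]{M19}. Theorem \ref{main} is proved in Section \ref{s:proof}. We first discuss its consequences and its sharpness, starting with the undecoupled version.

\begin{cor}\label{undec}
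Let $X_1,\ldots,X_n$ be independent variables from $\M$, and let $A$ be symmetric and vanish whenever two indices coincide. Let $(X^k_i)_i$, $k\le d$, be independent copies of $(X_i)_i$. Then \eqref{tails} and \eqref{moments} hold with $\sum_\ii a_\ii X_{i_1}\cdots X_{i_d}$ in place of $S_A$.
\end{cor}

\begin{proof}
Theorem \ref{decoupling} compares the tails, and hence the moments, of the two chaoses. Its factor $L$ in front of the probability is absorbed by using the first inequality of \eqref{tails} with $p+\ln L$ instead of $p$.
\end{proof}

For identically distributed variables the hypothesis cannot be weakened.

\begin{cor}\label{iid}
Let all $X^k_i$ be independent copies of a centered variable $X$ with $\|X\|_2=1/e$. Allow the constants to depend on $d$ and on the law of $X$.

\noindent{\rm(i)} Formula \eqref{moments} holds for every $p>2$ such that $X\in L_p$.

\noindent{\rm(ii)} The bounds \eqref{tails} hold for all $d,n,A,p$ if and only if $X\in L_r$ for some $r>2$.
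\end{cor}

\begin{proof}
If $X\in L_r$ for some $r>2$, fix one such $r$ and apply Theorem \ref{main}. This gives (i) and the sufficiency in (ii).

Conversely, suppose that the first inequality of \eqref{tails} holds for $d=1$ with a constant $C_0\ge1$. Take $n\ge e^{C_0}$, $A=(1,\ldots,1)\in\R^n$ and $q=\ln n$. By \eqref{cheb}, a vector from $T^1_q$ has at most $q/2$ coordinates of modulus greater than $1$, and none of modulus greater than $\sqrt n$. Hence $\nrm{A}{q}\le\sqrt{qn}+q\sqrt n/2\le2\sqrt n\ln n$. With $t_n=2C_0\sqrt n\ln n$ we get $\Pro(|\sum_{i\le n}X_i|>t_n)\le n^{-1/C_0}$.

Let $\tilde X_i=X_i-X_i'$, where $(X_i')$ is an independent copy of $(X_i)$. By L\'evy's inequality,
$$1-e^{-n\Pro(|\tilde X_1|>2t_n)}\le\Pro\Big(\max_{i\le n}|\tilde X_i|>2t_n\Big)\le2\Pro\Big(\Big|\sum_{i\le n}\tilde X_i\Big|>2t_n\Big)\le4n^{-1/C_0}.$$
So $\Pro(|\tilde X_1|>2t_n)\le8n^{-1-1/C_0}$ for large $n$. It follows that $\|X\|_r\le\|\tilde X_1\|_r<\infty$ for $2<r<2+2/C_0$.
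\end{proof}

Suppose that for some $p$ and $L$ we have
\begin{equation}\label{growth}
\rnm{A}{up}\le Lu^L\rnm{A}{p}\qquad\text{for all }u\ge1.
\end{equation}
Then we may use the upper tail bound at the levels $up$ and integrate in $u$. Together with the lower tail bound this gives
\begin{equation}\label{short}
\|S_A\|_p\sim\rnm{A}{p}\sim\nrm{A}{p},
\end{equation}
with constants depending also on $L$. Only the one-element blocks matter in \eqref{growth}, because an element of $T_{up}(I,s)$ with all $\rho^s_i\le1$ lies in $T_p(I,s)$ after division by $\sqrt u$.

\begin{rem}\label{recover}
Assume that all variables satisfy \eqref{doubling}, so that they belong to $\mathbb M(4,K)$. We claim that \eqref{growth} holds for all $p\ge1$ with $L=L(d,K)$. Then \eqref{short} recovers \cite[Theorem 2.1]{M19} and \cite[Theorem 1.2]{M26}.

Put $q=\max\{1,p/(2\ln(2K))\}$ and $b_i=\max\{1,\|X^k_i\|_q/2\}$. The Paley--Zygmund inequality gives $\Pro(|X^k_i|\ge\|X^k_i\|_q/2)\ge(2K)^{-2q}$, and $b_i=1$ if $q=1$. Thus $\hN^k_i(b_i)\le p$. If $x\in T^k_{up}$, then by Chebyshev's inequality and \eqref{doubling},
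$$|x_i|\le\max\{1,e\|X^k_i\|_{up}\}\le C(K)u^{\log_2K}b_i.$$
Lemma \ref{split} now shows that $T^k_{up}\subset C(K)u^{1+\log_2K}\operatorname{conv}T^k_p$, and the claim follows.

On the other hand, for $d=n=1$ and $A=(1)$ we have $\nrm{A}{2p}\le\max\{1,e^2\|X\|_p\}$. So if \eqref{moments} holds for all $p$ without the sum over $I$, then $X$ satisfies \eqref{doubling} with some $K$.
\end{rem}

\begin{rem}
The constants in \eqref{moments} must depend on $\alpha$, even for $d=1$. Let $X_i$ take each of the values $\pm\sqrt n/e$ with probability $1/(2n)$ and vanish otherwise, and let $a_i=e/\sqrt n$. For $n>e^p$ the right-hand side of \eqref{moments} is at most $e\sqrt p+1$. As $n\to\infty$, $S_A$ converges in law to a symmetrized Poisson variable, whose $L_p$-norm has order $p/\ln p$.
\end{rem}

In the following example the tails are neither log-concave nor log-convex, and the best constant in \eqref{doubling} tends to infinity with $R$. Our estimate is uniform in $R$.

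\begin{ex}
Let $\beta>2$ and $R\ge e$. Let $Z$ be symmetric, with $|Z|\le R$ and $\Pro(|Z|\ge t)=t^{-\beta}$ for $1\le t\le R$. Let $X^k_i$ be independent copies of $Z/\gamma$, where $\gamma=e\|Z\|_2$. For $p\ge\beta\ln R$ put $m_p=\lfloor p/(\beta\ln R)\rfloor$ and
$$K_p=(\sqrt pB_2^n\cap B_\infty^n)+R\,(m_pB_1^n\cap B_\infty^n).$$
Then, up to constants depending only on $d$ and $\beta$, $\|S_A\|_p$ equals the norm $\rnm{A}{p}$ computed with $K_p$ in place of each $T^k_p$.
\end{ex}

\begin{proof}
We have $e\le\gamma\le C(\beta)$, and \eqref{single} holds with $r=1+\beta/2$ and $\alpha=\alpha(\beta)$. If $t>1$ and $\hN(t)<\infty$, then $e\le\gamma t\le R$ and $\hN(t)=\beta\ln(\gamma t)$. Since $u/\ln u$ increases on $[e,\infty)$, we get $t\le R\hN(t)/(\beta\ln R)$. Hence $T^k_p\subset2K_p$. Next, $\hN(R/\gamma)\le\beta\ln R$, so $T^k_p$ contains all vectors with at most $m_p$ nonzero coordinates, each equal to $\pm R/\gamma$. Hence $K_p\subset(1+\gamma)\operatorname{conv}T^k_p$. Finally $K_{up}\subset2uK_p$, so \eqref{growth} holds and \eqref{short} applies.
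\end{proof}

Section \ref{s:prel} collects elementary lemmas, and Section \ref{s:one} gives a lower tail bound for linear forms. The decomposition on which the upper bounds rest is proved in Section \ref{s:sup}, and Section \ref{s:proof} completes the proof of Theorem \ref{main}. The quoted results are stated in the Appendix.

\section{Preliminary facts}\label{s:prel}

The first lemma is a standard comparison of moments.

\begin{lem}\label{hyper}
Let $q>2$. Let $\zeta^1,\ldots,\zeta^m$ be finite dimensional random vectors whose coordinates are all independent and centered, with $\|\zeta^l_i\|_q\le\beta\|\zeta^l_i\|_2<\infty$. Let $\mathcal F$ be the space of variables $f(\zeta^1,\ldots,\zeta^m)$ with $f$ affine in each of its $m$ arguments. There is $c=c(m,q,\beta)>0$ such that for every $Z\in\mathcal F$ and every finite family $(Z_i)$ in $\mathcal F$,
\begin{equation}\label{small}
\Pro\Big(|Z|\ge\frac12\|Z\|_2\Big)\ge c,\qquad\Pro\Big(\sum_i|Z_i|\ge c\sum_i\|Z_i\|_2\Big)\ge c.
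\end{equation}
\end{lem}

\begin{proof}
In this proof constants depend on $m,q,\beta$. We show by induction on $m$ that $\|Z\|_q\le C\|Z\|_2$, the case $m=0$ being trivial. Write $Z=V_0+\sum_iV_i\zeta^m_i$, where $V_0,V_1,\ldots$ depend only on $\zeta^1,\ldots,\zeta^{m-1}$. Symmetrization, Khintchine's inequality and the triangle inequality in $L_{q/2}$ give
$$\big(\E_{\zeta^m}|Z|^q\big)^{2/q}\le C\Big(V_0^2+\sum_iV_i^2\|\zeta^m_i\|_2^2\Big).$$
Taking $L_{q/2}$-norms and using the induction hypothesis, we obtain
$$\|Z\|_q^2\le C\Big(\|V_0\|_2^2+\sum_i\|V_i\|_2^2\|\zeta^m_i\|_2^2\Big)=C\|Z\|_2^2.$$
By H\"older's inequality, $\frac34\|Z\|_2^2\le\|Z\|_q^2\,\Pro(|Z|\ge\|Z\|_2/2)^{1-2/q}$. This proves the first bound in \eqref{small}. It implies
$$\E\sum_i|Z_i|\ge c\sum_i\|Z_i\|_2\ge c\Big\|\sum_i|Z_i|\Big\|_2,$$
and the second bound follows from the Paley--Zygmund inequality.
\end{proof}

Define $\psi(u)=\max\{-1,\min\{u,1\}\}$. Then
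\begin{equation}\label{psi}
\psi(u)^2=\min\{1,u^2\},\qquad|u-\psi(u)|\le u^2.
\end{equation}
The next lemma is the only place in the proof of the upper bounds where the $r$-th moment is used.

\begin{lem}\label{mgf}
Let $Y\in\M$, $\kappa=1-2/r$ and
$$F_1(v,y)=\psi(vy),\qquad F_2=-F_1,\qquad F_3=F_1^2,\qquad F_4(v,y)=\kappa\hN(y)\ind_{\{|vy|\ge1/2\}}.$$
Then $\hN(Y)<\infty$ almost surely, and there is $C_1=C_1(r,\alpha)$ such that
$$\ln\E e^{F_l(v,Y)}\le C_1\min\{1,v^2\}\qquad\text{for all }v\in\R\text{ and }l\le4.$$
\end{lem}

\begin{proof}
Let $l\le3$. Since $\E Y=0$, \eqref{psi} gives $|\E F_l(v,Y)|\le v^2$ and $\E F_l(v,Y)^2\le v^2$. As $|F_l|\le1$ and $e^u\le1+u+u^2$ on $[-1,1]$, we get $\E e^{F_l(v,Y)}\le\min\{e,1+2v^2\}$.

For $s\ge0$ the set $\{t\ge0\mid N(t)\ge s\}$ is a half-line, on which $\Pro(|Y|\ge t)\le e^{-s}$. Therefore $\Pro(N(Y)\ge s)\le e^{-s}$, and in particular $N(Y)<\infty$ almost surely. Let $\delta=\Pro(|vY|\ge1/2)$. By Chebyshev's inequality, $\delta\le\min\{1,(\alpha|v|)^r\}$. Since $\hN\le1+N$,
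$$\E e^{F_4(v,Y)}-1\le e\,\E e^{\kappa N(Y)}\ind_{\{|vY|\ge1/2\}}\le e\int_0^\infty\min\{\delta,u^{-1/\kappa}\}\,du=\frac{e\,\delta^{1-\kappa}}{1-\kappa}.$$
It remains to note that $\delta^{1-\kappa}=\delta^{2/r}\le\alpha^2\min\{1,v^2\}$.
\end{proof}

For probability measures $\nu\ll\mu$ let $D(\nu\|\mu)=\int\ln\frac{d\nu}{d\mu}\,d\nu$. Our noise has the density
\begin{equation}\label{student}
f(z)=\frac{8}{3\pi}(1+z^2)^{-3}.
\end{equation}
This law is symmetric, has variance $1/3$ and has a finite fourth moment.

\begin{lem}\label{shift}
Let $\xi$ be a finite vector of independent variables with density \eqref{student}. Let $\mu$ be the law of $\xi$ and $\nu_x$ the law of $x+\xi$. Then $D(\nu_x\|\mu)\le3\sum_i\ln(1+x_i^2)$.
\end{lem}

\begin{proof}
Relative entropy is additive over products, so we may work in dimension one. By Jensen's inequality and the symmetry of $\xi$,
$$D(\nu_x\|\mu)=3\,\E\ln\frac{1+(x+\xi)^2}{1+\xi^2}\le3\ln\Big(1+\E\frac{2x\xi+x^2}{1+\xi^2}\Big)\le3\ln(1+x^2).\qedhere$$
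\end{proof}

The last two lemmas are needed for the moments.

\begin{lem}\label{split}
Let $p,q\ge1$, $x\in T^k_q$ and $H=\{i\mid\hN^k_i(x_i)>p\}$. Then $|H|\le q/p$, and $(x_i\ind_{\{i\notin H\}})_i$ is a sum of at most $1+2q/p$ vectors from $T^k_p$.
\end{lem}

\begin{proof}
The bound on $|H|$ is clear. Divide $[n]\setminus H$ into the least possible number of groups such that the sum of $\hN^k_i(x_i)$ over each group is at most $p$. By minimality, this sum exceeds $p/2$ for all groups but at most one. The restrictions of $x$ to the groups are the required vectors.
\end{proof}

\begin{lem}\label{jumps}
Let $p\ge1$, let $\eta_1,\ldots,\eta_n\in L_p$ be independent and nonnegative, and let $R=(\sum_j\E\eta_j^p)^{1/p}$. Then $\|\sum_j\eta_j\ind_{\{\eta_j>2R\}}\|_p\le eR$.
\end{lem}

\begin{proof}
This is a simple inequality of Hoffmann-J{\o}rgensen type. We have $\sum_j\Pro(\eta_j>2R)\le2^{-p}$. Let $L_j$ be the number of $l\ne j$ with $\eta_l>2R$. It is independent of $\eta_j$, and
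$$\E2^{pL_j}\le\prod_l\big(1+2^p\Pro(\eta_l>2R)\big)\le e.$$
By H\"older's inequality,
$$\Big(\sum_j\eta_j\ind_{\{\eta_j>2R\}}\Big)^p\le\sum_j(1+L_j)^{p-1}\eta_j^p\le\sum_j2^{pL_j}\eta_j^p,$$
and the mean of the last sum is at most $eR^p$.
\end{proof}

\section{A tail estimate in the one dimensional case}\label{s:one}

In \cite{M19} lower tail bounds are deduced from a comparison of the moments of orders $p$ and $2p$. These moments may now be infinite, so we argue directly.

\begin{lem}\label{linear}
Let $Y_1,\ldots,Y_n$ be independent variables from $\M$ and let $p\ge1$. If $x_i\ge0$ and $\sum_i\hN_i(x_i)\le p$, then for every $b\in\R^n$,
$$\Pro\Big(\Big|\sum_ib_iY_i\Big|\ge c\sum_i|b_i|x_i\Big)\ge e^{-Cp}.$$
\end{lem}

\begin{proof}
Let $\tilde Y_i=Y_i-Y_i'$, where $(Y_i')$ is an independent copy of $(Y_i)$. Since $\Pro(|\sum_ib_i\tilde Y_i|\ge2t)\le2\Pro(|\sum_ib_iY_i|\ge t)$, it suffices to prove the estimate for $\sum_ib_i\tilde Y_i$. By symmetry we may then assume that $b_i\ge0$.

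Let $H=\{i\mid x_i>1\}$. For $i\in H$ we have $N_i(x_i)\ge2$, so
$$\Pro(\tilde Y_i\ge x_i/2)\ge\frac12\Pro(|Y_i|\ge x_i)\Pro(|Y_i'|\le1/2)\ge\frac{1-4e^{-2}}2e^{-N_i(x_i)}\ge e^{-2N_i(x_i)}.$$
By independence,
\begin{equation}\label{low1}
\Pro\Big(\sum_{i\in H}b_i\tilde Y_i\ge\frac12\sum_{i\in H}b_ix_i\Big)\ge e^{-2p}.
\end{equation}

The remaining coordinates satisfy $x_i\le1$ and $\sum_{i\notin H}x_i^2\le p$. The sequence $(\tilde Y_i)$ has the same law as $(\eps_i|\tilde Y_i|)$, where $\eps_i$ are independent random signs. By \eqref{small}, with probability at least $c$ we have $\sum_{i\notin H}b_ix_i|\tilde Y_i|\ge c\sum_{i\notin H}b_ix_i$. Applying Theorem \ref{rademacher} conditionally, with $w_i=b_i|\tilde Y_i|$, we obtain
\begin{equation}\label{low2}
\Pro\Big(\sum_{i\notin H}b_i\tilde Y_i\ge c\sum_{i\notin H}b_ix_i\Big)\ge e^{-Cp}.
\end{equation}
The events in \eqref{low1} and \eqref{low2} are independent, which completes the proof.
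\end{proof}

\section{A decomposition for suprema of processes}\label{s:sup}

We consider a process $\sum_jt_jY_j$ whose coefficient vectors are means of random vectors of small entropy. For each coefficient vector we remove a set of coordinates. The remaining sum is uniformly small, and the removed part of $Y$ satisfies the constraint which defines the deterministic norms.

\begin{prop}\label{decomp}
Let $Y_1,\ldots,Y_n$ be independent variables from $\M$ and let $p,K\ge1$. Let $v_1,\ldots,v_n$ be measurable functions on a probability space $(\Theta,\mu)$. Let $\mathcal Q$ be a family of probability measures $\nu\ll\mu$ with $v_j\in L_2(\nu)$, and put
$$t_j(\nu)=\int v_j\,d\nu,\qquad\sigma_j(\nu)=\Big(\int v_j^2\,d\nu\Big)^{1/2},\qquad B(\nu)=\{j\mid\sigma_j(\nu)|Y_j|>1\}.$$
Assume that every $\nu\in\mathcal Q$ satisfies
\begin{enumerate}
\item[\rm(i)] $D(\nu\|\mu)\le Kp$,
\item[\rm(ii)] $\nu(|v_j|\ge\sigma_j(\nu)/2)\ge1/K$ for all $j$,
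\item[\rm(iii)] $\sum_j\min\{1,\sigma_j(\nu)^2\}\le p$.
\end{enumerate}
Then there is a random variable $W=W(Y)\ge0$ with $\E e^W\le5$ such that almost surely, for all $\nu\in\mathcal Q$,
\begin{equation}\label{twoparts}
\Big|\sum_{j\notin B(\nu)}t_j(\nu)Y_j\Big|\le C(p+W)\qquad\text{and}\qquad\sum_{j\in B(\nu)}\hN_j(Y_j)\le C(p+W),
\end{equation}
where $C=C(K,r,\alpha)$.
\end{prop}

\begin{proof}
Let $F_{1,j},\ldots,F_{4,j}$ be the functions which Lemma \ref{mgf} associates with $Y_j$. Define
$$G_l(\theta)=\sum_j\Big(F_{l,j}(v_j(\theta),Y_j)-C_1\min\{1,v_j(\theta)^2\}\Big),\qquad W=\ln\Big(1+\sum_{l=1}^4\int e^{G_l}\,d\mu\Big).$$
By independence, $\E e^{G_l(\theta)}\le1$ for each $\theta$. Hence $\E e^W\le5$ by Fubini's theorem.

Fix a realization of $Y$ for which all $\hN_j(Y_j)$ are finite, so that the functions $G_l$ are bounded. Take any $\nu\in\mathcal Q$ and omit it from the notation. Since $\int\min\{1,v_j^2\}\,d\nu\le\min\{1,\sigma_j^2\}$, Lemma \ref{entropy} together with (i) and (iii) gives
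\begin{equation}\label{pac}
\sum_j\int F_{l,j}(v_j,Y_j)\,d\nu\le Q:=(C_1+K)p+W,\qquad l=1,\ldots,4.
\end{equation}

If $j\in B$ and $|v_j|\ge\sigma_j/2$, then $|v_jY_j|\ge1/2$. So (ii) and \eqref{pac} with $l=4$ yield
$$\frac\kappa K\sum_{j\in B}\hN_j(Y_j)\le Q,$$
which is the second inequality in \eqref{twoparts}. In the same way, (ii) and \eqref{pac} with $l=3$ yield
\begin{equation}\label{squares}
\frac1{4K}\sum_j\min\{1,\sigma_j^2Y_j^2\}\le Q.
\end{equation}

Finally, for every $j$,
$$\Big|t_jY_j\ind_{\{j\notin B\}}-\int\psi(v_jY_j)\,d\nu\Big|\le\min\{1,\sigma_j^2Y_j^2\}.$$
For $j\in B$ this holds because $|\psi|\le1$. For $j\notin B$ the minimum equals $\sigma_j^2Y_j^2$, and we use \eqref{psi}. Summing over $j$ and applying \eqref{squares} and \eqref{pac} with $l=1,2$, we get $|\sum_{j\notin B}t_jY_j|\le(1+4K)Q$.
\end{proof}

We now return to the setting of Theorem \ref{main} and write $Y_j=X^d_j$. Let $A_j$ be the array obtained from $A$ by fixing $i_d=j$, and let $A(y)=\sum_jy_jA_j$ for $y\in\R^n$. Adding the block $\{d\}$ to a partition of $[d-1]$ shows that
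\begin{equation}\label{addblock}
\rnm{A(y)}{p}\le\rnm{A}{q}\qquad\text{for }q\ge p\text{ and }y\in T^d_q.
\end{equation}
For $B\subset[n]$ put $Y_B=(Y_j\ind_{\{j\in B\}})_j$.

\begin{prop}\label{step}
For every $p\ge1$ there is a random variable $W=W(Y)\ge0$ with $\E e^W\le C$ and the following property. Almost surely there exists $B\subset[n]$ such that $Y_B\in T^d_{C(p+W)}$ and
$$\rnm{A(Y)}{p}\le C\Big(1+\frac Wp\Big)\rnm{A}{p}+\rnm{A(Y_B)}{p}.$$
\end{prop}

\begin{proof}
We may assume that $M=\rnm{A}{p}>0$. Fix a partition $\{I_1,\ldots,I_m\}$ of $[d-1]$ and points $s_l\in I_l$. Let $\Theta$ be the space of tuples $\theta=(\theta^1,\ldots,\theta^m)$ of arrays $\theta^l=(\theta^l_{\ii_{I_l}})$. (If $d=1$, then $m=0$ and $\Theta$ is a single point.) Call $x\in\Theta$ admissible if $x^l\in T_p(I_l,s_l)$ for all $l$ and \eqref{reduced} holds. Put
$$h_j(\theta)=\sum_{\ii:\,i_d=j}a_\ii\prod_{l=1}^m\theta^l_{\ii_{I_l}},\qquad\lambda=\frac p{2^mM},\qquad v_j=\lambda h_j.$$
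Let $\xi$ be a random element of $\Theta$ whose entries are independent with density \eqref{student}. Let $\mu$ be its law, and let $\mathcal Q$ consist of the laws $\nu_x$ of $x+\xi$ for admissible $x$. By multilinearity, $t_j(\nu_x)=\lambda h_j(x)$. We check the assumptions of Proposition \ref{decomp} with $K=K(d)$.

\emph{Condition} (i). For each $l$ we have $\sum_{\ii_{I_l}}\ln(1+(x^l_{\ii_{I_l}})^2)\le p$. If $|I_l|=1$, this follows from \eqref{cheb}. If $|I_l|\ge2$, then \eqref{reduced} gives $\sum_{\ii_{I_l}}(x^l_{\ii_{I_l}})^2\le p$. By Lemma \ref{shift}, $D(\nu_x\|\mu)\le3mp$.

\emph{Condition} (ii). The variable $h_j(x+\xi)$ is affine in each $\xi^l$, so Lemma \ref{hyper} applies with $q=4$.

\emph{Condition} (iii). Here we use the expansion from \cite{AA} in the form given in \cite[Section 3]{M26}. For $L\subset[m]$ let $U=U(L)=\bigcup_{l\in L}I_l$ and
$$b^L_{\ii_U,j}=\sum_{\ii_{[d-1]\setminus U}}a_{\ii_{[d-1]},j}\prod_{l\notin L}x^l_{\ii_{I_l}},\qquad w^L_j=\Big(\sum_{\ii_U}(b^L_{\ii_U,j})^2\Big)^{1/2}.$$
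Then
$$h_j(x+\xi)=\sum_{L\subset[m]}\sum_{\ii_U}b^L_{\ii_U,j}\prod_{l\in L}\xi^l_{\ii_{I_l}}.$$
The term corresponding to $L$ has $L_2$-norm $3^{-|L|/2}w^L_j$. Hence $\sigma_j:=\sigma_j(\nu_x)\le\lambda\sum_Lw^L_j$.

Let $u\in[0,1]^n$ satisfy $\sum_ju_j^2\le p$. The array $z_{\ii_U,j}=u_jb^L_{\ii_U,j}/w^L_j$ (with $0/0=0$) has $\rho^d_j(z)\le u_j\le1$, so it belongs to $T_p(U\cup\{d\},d)$. Thus $z$ and $(x^l)_{l\notin L}$ may be used together in the definition of $\rnm{A}{p}$, which gives $\sum_ju_jw^L_j\le M$. Summing over $L$, we obtain
\begin{equation}\label{dual}
\sum_ju_j\sigma_j\le\lambda2^mM=p.
\end{equation}
Suppose that $\Sigma=\sum_j\min\{1,\sigma_j^2\}>p$. The choice $u_j=\sqrt{p/\Sigma}\,\min\{1,\sigma_j\}$ gives $\sum_ju_j\sigma_j\ge\sqrt{p\Sigma}>p$, contrary to \eqref{dual}. This proves (iii).

Proposition \ref{decomp} now provides a variable $W$ such that almost surely, for every admissible $x$, the set $B=B(\nu_x)$ satisfies $Y_B\in T^d_{C(p+W)}$ and
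$$\Big|\sum_jh_j(x)Y_j\Big|\le\frac{C(p+W)}\lambda+\Big|\sum_{j\in B}h_j(x)Y_j\Big|\le C\Big(1+\frac Wp\Big)M+\rnm{A(Y_B)}{p}.$$
The number of partitions and of choices of $(s_l)$ depends only on $d$. Replace $W$ by the maximum of the corresponding variables, so that $\E e^W\le C$. Then take $B$ which maximizes $\rnm{A(Y_B)}{p}$ among the sets with $Y_B\in T^d_{C(p+W)}$. The assertion follows on taking the supremum over $x$, the partitions and $(s_l)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

Since $\rnm{\cdot}{p}\le\nrm{\cdot}{p}$, it is enough to prove the lower bounds for $\nrm{\cdot}{p}$ and the upper bounds for $\rnm{\cdot}{p}$.

\medskip\noindent\textbf{Lower bound for tails.}
We start with one block. Let $s\in I\subset[d]$ and $x\in T_p(I,s)$. We claim that for every array $b=(b_{\ii_I})$,
\begin{equation}\label{oneblock}
\Pro\Big(\Big|\sum_{\ii_I}b_{\ii_I}\prod_{k\in I}X^k_{i_k}\Big|\ge c\Big|\sum_{\ii_I}b_{\ii_I}x_{\ii_I}\Big|\Big)\ge e^{-Cp}.
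\end{equation}
Write the random sum as $\sum_iZ_iX^s_i$. The $Z_i$ are multilinear in the sequences $X^k$, $k\in I\setminus\{s\}$, and $\|Z_i\|_2=e^{1-|I|}\rho^s_i(b)$. By \eqref{small} and the Cauchy--Schwarz inequality, with probability at least $c$,
$$\sum_i|Z_i|\rho^s_i(x)\ge c\sum_i\rho^s_i(b)\rho^s_i(x)\ge c\Big|\sum_{\ii_I}b_{\ii_I}x_{\ii_I}\Big|.$$
Lemma \ref{linear}, applied conditionally on $(Z_i)$, gives \eqref{oneblock}.

Now choose a partition $\{I_1,\ldots,I_m\}$ and arrays $x^l\in T_p(I_l,s_l)$ for which the sum in \eqref{norm} is at least $\frac12\nrm{A}{p}$. For $0\le l\le m$ put
$$V_l=\sum_\ii a_\ii\prod_{k\in I_1\cup\cdots\cup I_l}X^k_{i_k}\prod_{l'>l}x^{l'}_{\ii_{I_{l'}}}.$$
Then $V_0\ge\frac12\nrm{A}{p}$ and $V_m=S_A$. By \eqref{oneblock}, given the sequences $X^k$ with $k\in I_1\cup\cdots\cup I_{l-1}$, the event $\{|V_l|\ge c|V_{l-1}|\}$ has conditional probability at least $e^{-Cp}$. So all these events occur together with probability at least $e^{-Cmp}$. This proves the second inequality in \eqref{tails}.

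\medskip\noindent\textbf{Lower bound for moments.}
The bound just proved gives $\|S_A\|_p\ge c\nrm{A}{p}$, and likewise for every array $A_{\ii_I}$. For $p\ge2$ and independent centered $Z_i$, symmetrization gives
$$2^p\,\E\Big|\sum_iZ_i\Big|^p\ge\E\Big|\sum_i\eps_iZ_i\Big|^p\ge\E\Big(\sum_iZ_i^2\Big)^{p/2}\ge\sum_i\E|Z_i|^p.$$
Applying this conditionally to each sequence $X^k$, $k\in I$, in turn, we obtain
$$2^{p|I|}\,\E|S_A|^p\ge\sum_{\ii_I}\E|S_{A_{\ii_I}}|^p\prod_{k\in I}\|X^k_{i_k}\|_p^p\ge c^p\sum_{\ii_I}\nrm{A_{\ii_I}}{p}^p\prod_{k\in I}\|X^k_{i_k}\|_p^p.$$
So each of the $2^d$ terms on the right-hand side of \eqref{moments} is at most $C\|S_A\|_p$.

\medskip\noindent\textbf{Upper bound for tails.}
We show by induction on $d$ that
$$\Pro\big(|S_A|>C\rnm{A}{Cp}\big)\le e^{-p}\qquad\text{for }p\ge1.$$
This is trivial for $d=0$. Suppose that it holds in order $d-1$ with a constant $C_0$, and put $q=2C_0p$. Given $Y=X^d$, the variable $S_A$ is a chaos of order $d-1$ with coefficients $A(Y)$. Hence, outside an event of probability at most $e^{-2p}$,
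$$|S_A|\le C_0\rnm{A(Y)}{q}.$$
Apply Proposition \ref{step} with $q$ in place of $p$. By Markov's inequality, $W\le Cp$ outside another event of probability at most $e^{-2p}$. In that case $Y_B\in T^d_{Cq}$, and \eqref{addblock} gives
$$\rnm{A(Y)}{q}\le C\rnm{A}{q}+\rnm{A}{Cq}.$$
Since $2e^{-2p}\le e^{-p}$, the induction step is complete.

\medskip\noindent\textbf{Upper bound for moments.}
We first prove that for every array $A$ of order at least one,
\begin{equation}\label{momstep}
\E\rnm{A(Y)}{p}^p\le C^p\Big(\rnm{A}{p}^p+\sum_j\|Y_j\|_p^p\,\rnm{A_j}{p}^p\Big).
\end{equation}
Let $\eta_j=|Y_j|\,\rnm{A_j}{p}$ and $R=(\sum_j\E\eta_j^p)^{1/p}$. Take $W$ and $B$ from Proposition \ref{step}, and apply Lemma \ref{split} to $Y_B$ with $q=C(p+W)$. The resulting set $H$ has at most $q/p$ elements. By the triangle inequality and \eqref{addblock},
\begin{align*}
\rnm{A(Y_B)}{p}&\le\Big(1+\frac{2q}p\Big)\rnm{A}{p}+\sum_{j\in H}\eta_j\\
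&\le\Big(1+\frac{2q}p\Big)\rnm{A}{p}+\frac{2q}pR+\sum_j\eta_j\ind_{\{\eta_j>2R\}}.
\end{align*}
Therefore, almost surely,
$$\rnm{A(Y)}{p}\le C\Big(1+\frac Wp\Big)\big(\rnm{A}{p}+R\big)+\sum_j\eta_j\ind_{\{\eta_j>2R\}}.$$
Since $W\ge0$ and $\E e^W\le C$, we have $\|W\|_p\le Cp$. Now \eqref{momstep} follows from Lemma \ref{jumps}.

It remains to show by induction on $d$ that
\begin{equation}\label{final}
\E|S_A|^p\le C^p\sum_{I\subset[d]}\sum_{\ii_I}\rnm{A_{\ii_I}}{p}^p\prod_{k\in I}\|X^k_{i_k}\|_p^p,
\end{equation}
where the term with $I=\emptyset$ is $\rnm{A}{p}^p$. Again $d=0$ is trivial. The induction hypothesis, used conditionally on $Y=X^d$, gives
$$\E|S_A|^p\le C^p\sum_{I\subset[d-1]}\sum_{\ii_I}\E\rnm{A_{\ii_I}(Y)}{p}^p\prod_{k\in I}\|X^k_{i_k}\|_p^p.$$
Apply \eqref{momstep} to each array $A_{\ii_I}$. Its two terms produce the summands of \eqref{final} indexed by $I$ and by $I\cup\{d\}$. This proves \eqref{final}, and taking $p$-th roots gives the upper bound in \eqref{moments}. \qed

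\appendix
\section{Appendix}

Apart from textbook inequalities, the proofs use only the three results below.

\begin{twr}[Montgomery-Smith \cite{MS}]\label{rademacher}
Let $\eps_i$ be independent random signs. For $w\in\R^n$ and $t>0$ put $K(w,t)=\inf\{\|w'\|_1+t\|w''\|_2\mid w=w'+w''\}$. There is a universal constant $L$ such that
$$\Pro\Big(\sum_iw_i\eps_i\ge L^{-1}K(w,t)\Big)\ge L^{-1}e^{-Lt^2}.$$
In particular, for $p\ge1$ and $x\in\sqrt pB_2^n\cap B_\infty^n$ we have $\Pro(\sum_iw_i\eps_i\ge c\sum_iw_ix_i)\ge e^{-Cp}$ with universal $c,C$, because $\sum_iw_ix_i\le K(w,\sqrt p)$.
\end{twr}

\begin{twr}[de la Pe\~na and Montgomery-Smith {\cite[Theorem 1]{PM}}]\label{decoupling}
Let $X_1,\ldots,X_n$ be independent and let $(X^k_i)_i$, $k\le d$, be independent copies of this sequence. Let $A$ be symmetric and vanish whenever two indices coincide, and put $S=\sum_\ii a_\ii X_{i_1}\cdots X_{i_d}$. There is $L=L(d)\ge1$ such that for all $t>0$,
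$$L^{-1}\Pro(|S_A|\ge Lt)\le\Pro(|S|\ge t)\le L\,\Pro(|S_A|\ge t/L).$$
\end{twr}

\begin{lem}[Donsker--Varadhan inequality, see {\cite[Lemma A.1]{AA}}]\label{entropy}
If $\nu\ll\mu$ are probability measures and $G$ is bounded and measurable, then
$$\int G\,d\nu\le D(\nu\|\mu)+\ln\int e^G\,d\mu.$$
\end{lem}

\begin{thebibliography}{99}

\bibitem{AZ} P. Abdalla and N. Zhivotovskiy, \emph{Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails}, arXiv:2205.08494.

\bibitem{Ad} R. Adamczak, \emph{Moment inequalities for U-statistics}, Ann. Probab. 34 (2006), 2288--2314.

\bibitem{AL} R. Adamczak and R. Lata{\l}a, \emph{Tail and moment estimates for chaoses generated by symmetric random variables with logarithmically concave tails}, Ann. Inst. Henri Poincar\'e Probab. Stat. 48 (2012), 1103--1136.

\bibitem{AA} I. Aden-Ali, \emph{On the injective norm of sums of random tensors and the moments of Gaussian chaoses}, arXiv:2503.10580.

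\bibitem{AC} J.-Y. Audibert and O. Catoni, \emph{Linear regression through PAC-Bayesian truncation}, arXiv:1010.0072.

\bibitem{BS} P. Buterus and H. Sambale, \emph{Some notes on moment inequalities for heavy-tailed distributions}, arXiv:2308.14410.

\bibitem{DT} A. Dalalyan and A. B. Tsybakov, \emph{Aggregation by exponential weighting, sharp PAC-Bayesian bounds and sparsity}, Mach. Learn. 72 (2008), 39--61.

\bibitem{PM} V. H. de la Pe\~na and S. J. Montgomery-Smith, \emph{Decoupling inequalities for the tail probabilities of multivariate U-statistics}, Ann. Probab. 23 (1995), 806--816.

\bibitem{GLZ} E. Gin\'e, R. Lata{\l}a and J. Zinn, \emph{Exponential and moment inequalities for U-statistics}, in: High Dimensional Probability II, Birkh\"auser, 2000, 13--38.

\bibitem{GK} E. D. Gluskin and S. Kwapie\'n, \emph{Tail and moment estimates for sums of independent random variables with logarithmically concave tails}, Studia Math. 114 (1995), 303--309.

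\bibitem{KL} K. Kolesko and R. Lata{\l}a, \emph{Moment estimates for chaoses generated by symmetric random variables with logarithmically convex tails}, Statist. Probab. Lett. 107 (2015), 210--214.

\bibitem{L97} R. Lata{\l}a, \emph{Estimation of moments of sums of independent real random variables}, Ann. Probab. 25 (1997), 1502--1513.

\bibitem{L99} R. Lata{\l}a, \emph{Tail and moment estimates for some types of chaos}, Studia Math. 135 (1999), 39--53.

\bibitem{L06} R. Lata{\l}a, \emph{Estimates of moments and tails of Gaussian chaoses}, Ann. Probab. 34 (2006), 2315--2331.

\bibitem{LL} R. Lata{\l}a and R. {\L}ochowski, \emph{Moment and tail estimates for multidimensional chaoses generated by positive random variables with logarithmically concave tails}, in: Stochastic Inequalities and Applications, Progr. Probab. 56, Birkh\"auser, 2003, 77--92.

\bibitem{M19} R. Meller, \emph{Tail and moment estimates for a class of random chaoses of order two}, Studia Math. 249 (2019), 1--32; arXiv:1708.05856.

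\bibitem{M26} R. Meller, \emph{Moment estimates for chaoses with regular moment growth}, arXiv:2610.05829.

\bibitem{MS} S. J. Montgomery-Smith, \emph{The distribution of Rademacher sums}, Proc. Amer. Math. Soc. 109 (1990), 517--522.

\bibitem{Z} G. Zhao, \emph{Fixed splits for Banach-valued chaoses}, arXiv:2612.04243.

\end{thebibliography}

\end{document}
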